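\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\pa}{\partial}
\newcommand{\tb}{\operatorname{tb}}
\newcommand{\tw}{\operatorname{tw}}
\newcommand{\rot}{\operatorname{rot}}
\newcommand{\OB}{\operatorname{OB}}
\newcommand{\st}{\mathrm{st}}

\title[Exact cobordisms from tight to overtwisted manifolds]
{Exact cobordisms from tight\\ to overtwisted contact manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct, in every odd dimension at least three, an exact symplectic cobordism with tight negative end and overtwisted positive end. It follows that no invariant whose vanishing passes down exact cobordisms, such as those of Symplectic Field Theory, can characterize tightness. In dimension three, where Weinstein cobordisms preserve tightness by theorems of Colin and Wand, the cobordism comes from a Lagrangian concordance, and its tight end admits an exact cobordism to every closed connected contact $3$-manifold. In higher dimensions the tight end is weakly fillable and the cobordism is a single Weinstein handle. In particular, Legendrian surgery does not preserve tightness in dimension five.
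\end{abstract}

\maketitle

\section{Introduction}\label{S:intr}
Let $Y$ be a closed $(2n+1)$-manifold, $n\ge 1$, with a contact form $\alpha$. Its {\em symplectization} is $Y\times\R$ with the form $d(e^t\alpha)$. An {\em exact cobordism} from $Y^-$ to $Y^+$ is a symplectic manifold $(X,d\beta)$ which, outside a compact set, consists of a negative half of the symplectization of $Y^-$ and a positive half of that of $Y^+$, with $\beta=e^t\alpha^\pm$ in these ends. We write $Y^-\prec Y^+$ if such a cobordism exists. The cobordism is {\em Weinstein} if it is built by attaching Weinstein handles to $Y^-$.

Contact manifolds are either {\em overtwisted}, in which case they are classified by homotopy data \cite{El,BEM}, or {\em tight}. Holomorphic curves are a principal tool for telling the two classes apart. Symplectic Field Theory (SFT) \cite{EGH} organizes them into invariants which are functorial under exact cobordisms. Its relative version \cite{E} does the same for Legendrian submanifolds and exact Lagrangian cobordisms. For the closed theories, functoriality means that vanishing is inherited downwards: if $Y^-\prec Y^+$ and the invariant of $Y^+$ is zero, then so is the invariant of $Y^-$. Contact homology vanishes for overtwisted manifolds \cite{Y,BvK,CMP}, and Avdek \cite{Av} showed that it can vanish for tight $3$-manifolds as well. One might hope that a finer theory of the same kind detects tightness. This would require a positive answer to the following geometric question.
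\begin{quote}
If $Y^-\prec Y^+$ and $Y^-$ is tight, must $Y^+$ be tight?
\end{quote}

For Weinstein cobordisms between closed $3$-manifolds the answer is yes, by Colin's theorem on connected sums \cite{Co} and Wand's theorem on Legendrian surgery \cite{Wa}. It becomes no if the $3$-manifolds are allowed to have boundary \cite{H3}, or if the symplectic cobordism need not be exact \cite{Ga,We}. See \cite{LW,We} for the relation $\prec$ and its connection with SFT. To our knowledge the question itself has been open in all dimensions, and above dimension three even for Weinstein cobordisms. We answer it in the negative in all dimensions.

\begin{thm}\label{t:main1}
There are infinitely many pairwise non-diffeomorphic closed connected tight contact $3$-manifolds $Y$ such that $Y\prec Y'$ for every closed connected contact $3$-manifold $Y'$, in particular for every overtwisted one.
\end{thm}

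Theorem \ref{t:main1} is proved in Section \ref{S:proofs}. It shows that the theorems of Colin and Wand do not extend from Weinstein cobordisms to exact ones. In higher dimensions they fail already for one handle. Let $\tau$ be the right-handed Dehn twist of $T^\ast S^2$, and write $\OB(F,\phi)$ for the contact open book with page $F$ and monodromy $\phi$.

\begin{thm}\label{t:main2}
For every $n\ge 2$ there is a closed connected contact $(2n+1)$-manifold which is weakly fillable and tight, and which becomes overtwisted when a single Weinstein handle of index $3$ is attached. For $n=2$ one may take $\OB(T^\ast S^2,\tau^{-2})$, and the handle attachment is a Legendrian surgery.
\end{thm}

Theorem \ref{t:main2} is also proved in Section \ref{S:proofs}. For $n\ge 3$ the handle is subcritical. The two theorems have the following consequence.

\begin{cor}\label{c:main}
Fix $n\ge1$. Consider a property of closed connected contact $(2n+1)$-manifolds which holds for all overtwisted manifolds, and which passes from $Y^+$ to $Y^-$ whenever $Y^-\prec Y^+$. Then it also holds for some tight manifold.
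\end{cor}

The corollary applies to the vanishing of contact homology \cite{Pa}, to the vanishing of the contact class in embedded contact homology \cite{HT}, and to any combination or refinement of these which retains functoriality.

We describe the proofs and their sources. The manifold $Y$ of Theorem \ref{t:main1} is glued from two Legendrian knot exteriors, in such a way that stabilizations can be moved from one knot to the other. The first knot lies in the standard $S^3$. It is a highly stabilized representative of the sum of two figure-eight knots. The second is a torus knot in an overtwisted sphere. Its exterior stays tight under a large prescribed number of stabilizations, and then becomes overtwisted. By a theorem of Dimitroglou Rizell \cite{DR}, used in \cite{DRG} to produce non-regular concordances, the first knot is Lagrangian concordant to a stabilized unknot. This gives the cobordism. The unknot can give up four more stabilizations than the first knot can, which is enough to make the positive end overtwisted.

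The main work is to prove that $Y$ is tight, since by construction no functorial invariant sees this. We use the state traversal method of Colin and Honda \cite{Co,H3} twice. The torus knots belong to the class studied by Etnyre, Min, and Mukherjee \cite{EMM}, and our treatment of them adapts arguments from \cite{EMM} and \cite{EH4}. We prove what we need about them directly.

Theorem \ref{t:main2} starts from Seidel's observation \cite{Se} that $\tau^2$ becomes Hamiltonian isotopic to the identity after a small non-exact deformation. Murphy and Siegel \cite{MS} used this to construct non-flexible subdomains of flexible Weinstein domains. We use it to construct a weak filling. To raise the dimension we use branched covers of Bourgeois manifolds, as in \cite{Pr,Gi}.

The torus knots are studied in Section \ref{S:knots}, and the glued $3$-manifolds in Section \ref{S:glue}. Section \ref{S:weak} contains the constructions in higher dimensions. The main results are deduced in Section \ref{S:proofs}. Appendix \ref{A:A} fixes conventions and states the facts (A1)--(A7) from convex surface theory that we use.

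\section{Torus knots in an overtwisted sphere}\label{S:knots}
This section concerns the second of the two knots. The ambient sphere is introduced in Subsection \ref{s:sphere}. In Subsection \ref{s:adm} we single out a class of knots with tight exteriors, and in Subsection \ref{s:thick} we study how their neighborhoods thicken. Throughout, $N(C)$ is a standard neighborhood of a Legendrian knot $C$, $E(C)$ is the closure of its complement, $S_\pm$ are the two stabilizations, and $S^a=S_+^aS_-^a$.

\subsection{The sphere}\label{s:sphere}
Fix an integer $P\ge 3$ and let $Q=P+1$. Choose a basis $h,f$ of $H_1(T^2)$ and give $mh+pf$ the slope $p/m$. Thus $f$ has slope $\infty$ and meets a curve of slope $p/m$ in $|m|$ points.

Let $V_-$ and $V_+$ be standard solid tori, both with dividing slope $0$, and with meridians of slopes $1/Q$ and $1/P$, respectively. Glue them so that $V_+$ lies on the positive side of the common boundary. The result is a contact $3$-sphere $M$. By (A3), the slopes of convex tori in $V_-$ fill the arc $(1/Q,0]$, which passes through $1/P$, $1$, and $\infty$. Those in $V_+$ fill the arc $[0,1/P)$.

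A {\em Heegaard torus} is a torus $T$ isotopic to $\pa V_-$. We denote its sides by $M_\pm(T)$. A {\em splitting} is a simple Heegaard torus of slope $0$ with both sides tight. Its sides are then standard solid tori.

A {\em fiber} is a curve of slope $\infty$ on a Heegaard torus. It is a $(P,\pm Q)$ torus knot. The torus gives it a framing, and we write $\tw(C)$ for the twisting of a Legendrian fiber $C$ in this framing. The framing differs from the Seifert framing by the even number $\pm PQ$, so $\tw(C)+\rot(C)$ is odd.

\begin{lma}\label{l:loose}
Let $L$ be a ruling fiber on a splitting $S$. Then $\tw(L)=-1$, $\rot(L)=0$, and $E(S^PL)$ is overtwisted.
\end{lma}

\begin{proof}
The curve $L$ meets the dividing set twice, so $\tw(L)=-1$. The tangent vectors of the ruling give a section of the contact planes along $S$. It extends over both sides, since a convex meridian disk has a single dividing arc and hence relative Euler number $0$. Thus $\rot(L)=0$.

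Let $T\subset M_+(S)$ be a simple torus of slope $1/Q$, and let $L'$ be a ruling fiber on $T$, so that $\tw(L')=-Q$. Join $L$ to $L'$ by a convex annulus in the layer between $S$ and $T$. A boundary-parallel arc along $L$ would, by (A2), give a torus of slope $\infty$ in this layer, where all slopes lie in $[0,1/Q]$. So there is no such arc, and by (A1), $L'$ is a $P$-fold stabilization of $L$.

The dividing curves of $T$ are meridians of $M_-(T)$. Hence the interior of $M_-(T)$ contains an overtwisted disk, which is disjoint from $L'$. Finally, $S^PL$ is a stabilization of $L'$.
\end{proof}

Let $I$ denote the arc of slopes $(1/(P-1),0]$, which contains $\infty$.

\begin{lma}\label{l:slope}
Let $T$ be a convex Heegaard torus which is disjoint from and parallel to a splitting $S$. Assume that $T$ contains a Legendrian fiber $C$ with
\begin{equation}\label{e:bound}
-\tw(C)+|\rot(C)|\le 2P-3.
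\end{equation}
Then the slope of $T$ lies in $I$.
\end{lma}

\begin{proof}
Suppose not. Then the slope is a rational number $p/m$ with $0<p/m\le 1/(P-1)$. Since $m\le-\tw(C)\le 2P-3$, we have $p=1$. Moreover, $m\ge P-1$ if $T\subset M_-(S)$, and $m\ge P+1$ if $T\subset M_+(S)$.

By (A3) there is a simple torus $T'$ of slope $1/m$ between $T$ and $S$. The layer between $T'$ and $S$ is a basic slice, and the layer between $T$ and $T'$ is non-rotative. Let $L'$ be a ruling fiber on $T'$, so that $\tw(L')=-m$. By (A4), the relative Euler class of the basic slice is dual to $\pm((m+1)h+f)$ if $T\subset M_-(S)$, and to $\pm((m-1)h+f)$ if $T\subset M_+(S)$. By Lemma \ref{l:loose}, $|\rot(L')|$ equals $m+1$ in the first case and $m-1$ in the second. In both cases
$$
-\tw(L')+|\rot(L')|\ge 2P-1.
$$

Join $L'$ to $C$ by a convex annulus in the non-rotative layer. A bypass along $L'$ would change the slope, so all $2m$ dividing arcs which start on $L'$ end on $C$. There are $-\tw(C)-m$ further arcs, and (A1) gives $|\rot(C)-\rot(L')|\le -\tw(C)-m$. Hence
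$$
-\tw(C)+|\rot(C)|\ge-\tw(L')+|\rot(L')|,
$$
which contradicts \eqref{e:bound}.
\end{proof}

\subsection{Admissible knots}\label{s:adm}
Call a Heegaard torus {\em inner} if, for some splitting $S$, it lies in the interior of $M_-(S)$ and is parallel to $S$.

\begin{dfn}\label{d:adm}
A Legendrian fiber $C$ is {\em admissible} if it lies on an inner torus, $\tw(C)\le 0$, and \eqref{e:bound} holds.
\end{dfn}

Admissibility is invariant under Legendrian isotopy. A stabilization of an admissible knot is admissible provided it satisfies \eqref{e:bound}. A ruling fiber on a splitting is admissible, since a small push-off of a splitting is again a splitting.

\begin{lma}\label{l:inner}
Let $C$ be an admissible knot on an inner torus $T_0$. Then every convex torus which is isotopic to $T_0$ relative to $C$ is inner and has tight sides. Furthermore, $E(C)$ is tight.
\end{lma}

\begin{proof}
Let $T\subset M_-(S)$ be a convex inner torus containing $C$. The side $M_-(T)$ is tight, and by Lemma \ref{l:slope} the slope of $T$ lies in $I$. Choose a simple torus $T_1\subset M_-(T)$ whose slope $s\in I$ strictly precedes that of $T$, and then a simple torus $T_2\subset M_-(T_1)$ of slope $1/P$. The layer between $T_2$ and $S$ is a basic slice. Hence all signs in the layer $W$ between $T_1$ and $S$ are equal.

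Consider the solid torus $M_+(T_1)=W\cup M_+(S)$, which has meridian $1/P$. The slopes $1/(P-1)$ and $0$ span a Farey edge which separates $s$ from $1/P$. The shortest positive path from $s$ to $1/P$ therefore passes through $0$, and it ends with the edge from $0$ to $1/P$. By (A4), $M_+(T_1)$ is tight, and so is its subset $M_+(T)$.

Also by (A4), any simple torus $S'\subset M_+(T_1)$ of slope $0$ cuts off a layer with the same signs as $W$. Thus $M_-(S')$ is contactomorphic to $M_-(S)$. We conclude that {\em every such $S'$ is a splitting}.

Now let $T'$ be a convex torus containing $C$, which is parallel to $T$ and lies on one side of it. We claim that $T'$ is inner. This is clear if $T'\subset M_-(T)$, so assume $T'\subset M_+(T)$. If the slope of $T'$ were in $(0,1/P)$, there would be a torus $S'$ as above between $T_1$ and $T'$, contrary to Lemma \ref{l:slope}. So the slope lies in $[s,0]$. Then there is a torus $S'$ as above in the interior of $M_+(T')$, and $T'$ is inner.

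Perturb $T_0$ to be convex, keeping $C$ fixed. The first assertion then follows by induction from (A7).

If there were an overtwisted disk in the complement of $C$, we could move $T_0$ off it by a smooth isotopy fixing $C$, and then make the new torus convex. One of its sides would be overtwisted, which is impossible.
\end{proof}

Two fibers are {\em parallel} if they bound an embedded annulus which induces their given framings.

\begin{lma}\label{l:parallel}
Let $C$ be admissible and let $C'$ be a Legendrian fiber parallel to $C$ with $\tw(C')=0$. Then $|\rot(C')|=1$ and $C'$ is admissible.
\end{lma}

\begin{proof}
The inner torus through $C$ can be isotoped relative to $C$ so that it contains $C'$, and then made convex relative to $C\cup C'$. By Lemma \ref{l:inner} it lies in $M_-(S)$ for some splitting $S$. In the tight manifold $M_-(S)$, a convex annulus from $C'$ to a ruling fiber on $S$ has exactly one dividing arc. By (A1) and Lemma \ref{l:loose}, $|\rot(C')|\le 1$. Since $\rot(C')$ is odd, the lemma follows.
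\end{proof}

\subsection{Thickening}\label{s:thick}
On tori parallel to $\pa N(C)$ we use {\em knot slopes}: the meridian has slope $\infty$ and the framing has slope $0$.

\begin{lma}\label{l:thick}
Let $C$ be admissible and let $T\subset E(C)$ be a convex torus parallel to the boundary. Then the collar cut off by $T$ is minimally twisting, and the knot slope of $T$ lies in $[\tw(C),0]$. If this slope is not $0$, then the collar is contained in a larger collar cut off by a simple torus of knot slope $0$.
\end{lma}

\begin{proof}
Stabilizing $C$ enlarges its exterior. We may therefore assume that $\tw(C)=-(2P-3)$ and $\rot(C)=0$. All the constructions below take place in the tight manifold $E(C)$. Let $N'\supset N(C)$ be the solid torus bounded by $T$.

\smallskip
{\em Step 1. No boundary-parallel convex torus has knot slope $\infty$.}
Otherwise, by (A3), $E(C)$ has a collar which is a basic slice with slopes $\tw(C)$ and $\infty$. This slice contains a simple torus of slope $0$, which bounds a standard neighborhood of a knot $C'$ with $\tw(C')=0$. All slices inside a basic slice have the same sign. So $C=S_+^{2P-3}C'$ or $C=S_-^{2P-3}C'$, and $|\rot(C')|=2P-3>1$. On the other hand, a Legendrian divide on $\pa N(C')$ is Legendrian isotopic to $C'$ and parallel to $C$. This contradicts Lemma \ref{l:parallel}.

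By (A3) it follows that every collar is minimally twisting and ends at a knot slope in $[\tw(C),\infty)$.

\smallskip
{\em Step 2. There is a Legendrian fiber with $\tw=0$ outside $N'$.}
The complement of $N'$ is Seifert fibered, and its singular fibers are the cores of the two Heegaard solid tori. Take standard neighborhoods $U_\pm$ of sufficiently stabilized Legendrian representatives of these cores, disjoint from $N'$. The slopes of $\pa U_-$ and $\pa U_+$ are
$$
\frac{t_-+1}{P+t_-Q}\quad\text{and}\quad\frac{t_++1}{Q+t_+P},\qquad t_\pm\ge 1.
$$
Join ruling fibers on $\pa U_-$ and $\pa U_+$ by a convex vertical annulus $A$ disjoint from $N'$. If $A$ has a boundary-parallel arc, enlarge $U_-$ or $U_+$ by the corresponding bypass, and repeat. By (A2), each such step lowers $t_\pm$ by one until $t_\pm=0$. After that the slopes run through
$$
\tfrac1P,\ \tfrac1{P-1},\ \dots,\ 1,\ \infty\quad\text{for }U_-,
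\qquad\qquad \tfrac1Q,\ 0,\ \infty\quad\text{for }U_+.
$$
If one of the slopes reaches $\infty$, a Legendrian divide on that torus is the desired fiber.

Otherwise the process stops at an annulus all of whose arcs cross from one side to the other. The two slopes $p_\pm/m$ then have the same denominator. Remove $U_-$, $U_+$, and a neighborhood of $A$ from $M$, and round the edges. This leaves a solid torus which contains $N'$ and has convex boundary of knot slope
$$
\sigma=-\frac{m}{1+p_+-p_-}.
$$
Here $p_+-p_-$ is the contribution of the two tori and $1$ is that of the four edges, as in \cite{EH4}.

Equal denominators occur in only two ways. The first is $m=1$, $p_-=1$, $p_+=0$, which gives $\sigma=\infty$. The second is $t_-=1+Pi$, $t_+=1+Qi$ with $i\ge 0$, which gives
$$
\sigma=-\frac{P+Q+PQi}{1+i}\le -(P+Q)<\tw(C).
$$
Both contradict Step 1.

\smallskip
{\em Step 3.}
Suppose that the knot slope of $T$ is not $0$. Join a ruling curve of knot slope $0$ on $T$ to the fiber from Step 2 by a convex annulus outside $N'$. By (A1) this annulus contains a bypass for $T$. Attach it and repeat. By (A2) we arrive at a simple torus of knot slope $0$. The collar which it cuts off contains $T$ and is minimally twisting by Step 1. In particular, the slope of $T$ lies in $[\tw(C),0]$.
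\end{proof}

\section{Gluing knot exteriors}\label{S:glue}
We now glue the exteriors from Section \ref{S:knots} to exteriors of knots in the standard contact $S^3$. Subsection \ref{s:cob} shows that Lagrangian concordances induce exact cobordisms between the glued manifolds. Subsection \ref{s:bal} specifies the pairs of knots that we use, and Subsection \ref{s:tight} proves tightness.

\subsection{Concordances and cobordisms}\label{s:cob}
Let $\Lambda\subset S^3$ and $C\subset M$ be oriented Legendrian knots. Define the closed contact manifold
$$
Y(\Lambda,C)=E(\Lambda)\cup E(C)
$$
by gluing the convex boundaries so that meridians match and dividing sets match.

A basic slice between consecutive integer slopes, adjacent to the gluing torus, can be regarded as part of either exterior. By (A5) it is a stabilization layer for both knots. For both knots, the sign of the stabilization is given by the relative Euler class of the slice on a longitudinal annulus. After reversing the orientation of $C$ if necessary, the two signs agree, and we have
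\begin{equation}\label{e:shift}
Y(S_\pm\Lambda,C)=Y(\Lambda,S_\pm C).
\end{equation}

A {\em Lagrangian concordance} from $\Lambda^-$ to $\Lambda^+$ is an embedded Lagrangian cylinder in $S^3\times\R$ which agrees with $\Lambda^\pm\times\R$ near $\pm\infty$. The next lemma is a variant of the satellite construction in \cite{CNS}.

\begin{lma}\label{l:cob}
If there is a Lagrangian concordance from $\Lambda^-$ to $\Lambda^+$, then $Y(\Lambda^-,C)\prec Y(\Lambda^+,C)$.
\end{lma}

\begin{proof}
Let $\alpha$ be the contact form on $S^3$, and let $(N,\alpha_0)$ be a standard neighborhood of the zero section in $J^1(S^1)$. If $N$ is small enough, the Lagrangian neighborhood theorem gives a symplectic embedding $\Phi\colon N\times\R\to S^3\times\R$ onto a neighborhood of the concordance. It can be chosen so that near $\pm\infty$ it is the symplectization of a strict contact embedding onto $N(\Lambda^\pm)$.

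The closed form $\Phi^\ast(e^t\alpha)-e^t\alpha_0$ vanishes near both ends. It therefore equals $du$, where $u=0$ near $-\infty$ and $u$ is a constant $c$ near $+\infty$. Choose a function $g(t)$ equal to $0$ near $-\infty$ and to $c$ near $+\infty$. Then $\beta=e^t\alpha-dg$ satisfies $\Phi^\ast\beta=e^t\alpha_0+dv$, where $v$ has compact support.

Identify a collar of $\pa N$ with a collar of $\pa E(C)$, and extend $\alpha_0$ from this collar to a contact form $\alpha_1$ on $E(C)$. Replace $\Phi(N\times\R)$ by $E(C)\times\R$, and extend $\beta$ as $e^t\alpha_1+dv_1$, where $v_1$ has compact support and agrees with $v$ over the collar. The result is the required cobordism.
\end{proof}

The concordances come from the following result.

\begin{thm}[Dimitroglou Rizell \cite{DR}; see also \cite{DRG}]\label{t:DR}
Let $\Lambda^-,\Lambda^+\subset S^3$ be smoothly concordant Legendrian knots with the same $\tb$ and the same $\rot$. For all sufficiently large $a$ there is a Lagrangian concordance from $S^a\Lambda^-$ to $S^a\Lambda^+$.
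\end{thm}

The result of \cite{DR} is stated for totally real concordances. It says that such a concordance can be approximated by a Lagrangian one after sufficiently many stabilizations of both signs at its ends. Equality of $\tb$ and of $\rot$ means that the algebraic numbers of positive and of negative complex points of a smooth concordance both vanish. These points can then be removed by the cancellation theorem of Eliashberg and Harlamov, see \cite{F}. Finally, Lagrangian concordance is preserved by further stabilization of both ends \cite{Ch}.

\subsection{Balanced pairs}\label{s:bal}
Let $K$ be the connected sum of two figure-eight knots. It has the following properties.
\begin{itemize}
\item[(K1)] $K$ is smoothly slice.
\item[(K2)] Every Legendrian representative of $K$ satisfies $\tb+|\rot|\le-5$, and there is one with $\tb=-5$.
\item[(K3)] Every solid torus in $S^3$ with convex boundary and core of type $K$ is contained in a concentric one with boundary slope $-5$.
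\end{itemize}
Property (K1) holds because the figure-eight knot is its own reversed mirror image. Property (K2) follows from the classifications of Legendrian figure-eight knots \cite{EH1} and of connected sums \cite{EH3}. Property (K3) follows from uniform thickness. This was proved for the figure-eight knot by Conway and Min \cite{CM}, and it is preserved by connected sums \cite{EH4}.

\begin{dfn}
A pair $(\Lambda_1,\Lambda_2)$ is {\em balanced} if $\Lambda_1\subset S^3$ is a Legendrian knot of type $K$, $\Lambda_2\subset M$ is admissible, and
\begin{equation}\label{e:bal}
\tb(\Lambda_1)+\tw(\Lambda_2)=-2P-2,\qquad \rot(\Lambda_1)+\rot(\Lambda_2)=0.
\end{equation}
\end{dfn}

Note that \eqref{e:bal} and (K2) together imply \eqref{e:bound}:
\begin{equation}\label{e:auto}
-\tw(\Lambda_2)+|\rot(\Lambda_2)|=2P+2+\tb(\Lambda_1)+|\rot(\Lambda_1)|\le 2P-3.
\end{equation}

\subsection{Tightness}\label{s:tight}
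Let $Y$ be the manifold glued from a balanced pair, and write $X_1=S^3$ and $X_2=M$. In this subsection all tori in $Y$ are isotopic to the gluing torus, and they carry the meridian and longitude classes transported along the isotopy. Such a torus $T$ has two sides. We let $Y_1(T)$ be the one which is an exterior of $K$, and $Y_2(T)$ the other. When $i\in\{1,2\}$ is given, $j$ denotes the other index.

A simple torus $T$ is {\em standard} if there is a balanced pair $(\Lambda_1,\Lambda_2)$ with contactomorphisms $Y_i(T)\cong E(\Lambda_i)$, $i=1,2$, which respect meridians and longitudes. The gluing torus is standard. Both sides of a standard torus are tight, by Lemma \ref{l:inner}.

A convex torus has a knot slope as seen from each side, and the two slopes add up to $-2P-2$. We call it {\em $1$-extremal} if the first slope is $-5$, and {\em $2$-extremal} if the second is $0$. No torus is both. For a balanced pair, (K3), (A3), and Lemma \ref{l:thick} give the following for $i=1,2$.
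\begin{itemize}
\item[(U)] Every convex torus parallel to the boundary of $E(\Lambda_i)$ cuts off a minimally twisting collar. If the torus is not $i$-extremal, then this collar lies in a larger one cut off by a simple $i$-extremal torus.
\end{itemize}

\begin{lma}\label{l:cases}
Let $T$ be a convex torus which is disjoint from and parallel to a standard torus. Then both sides of $T$ are tight, and one of the following holds.
\begin{itemize}
\item[(i)] There is a standard torus on each side of $T$.
\item[(ii)] $T$ is not simple, it is $i$-extremal for some $i$, and there is a standard torus $T_1\subset Y_j(T)$ such that the layer between $T$ and $T_1$ is non-rotative.
\end{itemize}
\end{lma}

\begin{proof}
Let $T_0$ be the standard torus, let $(\Lambda_1,\Lambda_2)$ be its pair, and choose $i$ so that $T\subset Y_i(T_0)=E(\Lambda_i)$.

We first show that every simple $i$-extremal torus $T_1\subset E(\Lambda_i)$ is standard. By (U), (A4), and (A5), it bounds in $X_i$ a standard neighborhood of a knot $\Lambda_i'$, and $\Lambda_i$ is an iterated stabilization of $\Lambda_i'$. By \eqref{e:shift}, $Y_j(T_1)$ is the exterior of the corresponding stabilization $\Lambda_j'$ of $\Lambda_j$. The new pair satisfies \eqref{e:bal}. If $i=1$, then $\Lambda_2'$ is admissible by \eqref{e:auto}. If $i=2$, then it is admissible by Lemma \ref{l:parallel}, applied to a Legendrian divide on $T_1$.

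If $T$ is not $i$-extremal, then (U) gives such a torus $T_1$ beyond $T$, and (i) holds. If $T$ is $i$-extremal, then there is such a torus $T_1$ between $T_0$ and $T$ by (A3); we take $T_1=T_0$ if $T_0$ is $i$-extremal. If in addition $T$ is simple, then $T$ and its small push-offs are standard, and (i) holds. Otherwise (ii) holds.

In case (i), each side of $T$ is contained in a side of a standard torus and hence is tight. In case (ii) the same is true of $Y_i(T)$. The side $Y_j(T)$ is obtained from $Y_j(T_1)$ by adding a tight non-rotative layer. By (A6) this layer embeds in an invariant neighborhood of $T_1$, so $Y_j(T)$ is tight as well.
\end{proof}

\begin{lma}\label{l:step}
Let $T$ be as in Lemma \ref{l:cases}, and let $T'$ be a convex torus which is disjoint from and parallel to $T$. Then $T'$ is disjoint from and parallel to a standard torus.
\end{lma}

\begin{proof}
This is immediate if there is a standard torus on the side of $T$ opposite to $T'$. We may therefore assume that (ii) holds and that $T'\subset Y_j(T)$. Let $(\Lambda_1,\Lambda_2)$ be the pair of $T_1$, and let $W_1$ be the layer between $T$ and $T_1$.

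By (A6) we can regard $Y_j(T)=W_1\cup E(\Lambda_j)$ as a subset of the exterior of a smaller standard neighborhood of $\Lambda_j$. In this exterior there is a simple torus $T_2\subset Y_j(T)$ which has the slope of $T$ and is disjoint from $T'$. Indeed, if the slopes of $T$ and $T'$ differ, then (A3) gives $T_2$ between them. If they agree, then $T'$ is not $j$-extremal, and (U) and (A3) give $T_2$ beyond $T'$. We show that $T_2$ is standard.

By (U), the collar cut off by $T_2$ in the exterior of $\Lambda_j$ is non-rotative. Both of its boundary components are simple, so it is invariant. Hence $Y_j(T_2)\cong E(\Lambda_j)$. The layer $W_2$ between $T$ and $T_2$ is non-rotative as well.

For the other side, write $X_i=Y_i(T)\cup N$, where $N=W_1\cup N(\Lambda_i)$. The solid torus $N$ is tight by (A6). The layers $W_1$ and $W_2$ are two non-rotative collars of $T$ in the tight manifold $Y_j(T)$. By (A6), $N$ is therefore also the union of $W_2$ and a standard neighborhood of a knot $\Lambda_i'$ with the same twisting as $\Lambda_i$. Thus
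$$
Y_i(T_2)=Y_i(T)\cup W_2\cong E(\Lambda_i').
$$

It remains to see that the new pair is balanced. If $i=1$, then $\Lambda_1$ and $\Lambda_1'$ both have $\tb=-5$, and hence $\rot=0$ by (K2). If $i=2$, let $D$ be a Legendrian divide on $T$. It has $\tw(D)=0$ and is parallel, inside $N$, to both $\Lambda_2$ and $\Lambda_2'$. Two applications of Lemma \ref{l:parallel} show that $D$, and then $\Lambda_2'$, are admissible. Convex annuli in $N$ between these curves have no dividing arcs, so (A1) gives $\rot(\Lambda_2')=\rot(D)=\rot(\Lambda_2)$.
\end{proof}

\begin{lma}\label{l:tight}
If $(\Lambda_1,\Lambda_2)$ is balanced, then $Y(\Lambda_1,\Lambda_2)$ is tight.
\end{lma}

\begin{proof}
Suppose that there is an overtwisted disk. Move the gluing torus off it by a smooth isotopy, and make the resulting torus $T$ convex. By (A7) and Lemma \ref{l:step}, $T$ is disjoint from and parallel to a standard torus. By Lemma \ref{l:cases} both of its sides are tight, a contradiction.
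\end{proof}

\section{Weak fillings and Weinstein handles}\label{S:weak}
We turn to higher dimensions. The five-dimensional example is constructed in Subsection \ref{s:five}, and Subsection \ref{s:raise} explains how to raise its dimension.

Following \cite{MNW}, a compact symplectic manifold $(X,\omega)$ is a {\em weak filling} of its oriented boundary $(Y^{2n+1},\ker\alpha)$ if $\alpha\wedge(d\alpha)^n>0$ and
$$
\alpha\wedge(\omega+s\,d\alpha)^n>0\quad\text{on $Y$ for all }s\ge0.
$$
An overtwisted manifold contains a small plastikstufe \cite{BEM,CMP}, and a manifold which contains one has no semipositive weak filling \cite{MNW}. A filling on which $c_1$ vanishes on $\pi_2$ is semipositive. Hence the boundary of such a weak filling is tight.

\subsection{Dimension five}\label{s:five}
\begin{lma}\label{l:five}
The contact manifold $\OB(T^\ast S^2,\tau^{-2})$ has a weak filling with $c_1=0$.
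\end{lma}

\begin{proof}
Let $\lambda=p\,dq$ on $T^\ast S^2$ and let $\omega_t=d\lambda+t\sigma$, where $\sigma$ is the pull-back of the area form and $|t|<\frac12$. The action of $SO(3)$ is Hamiltonian for $\omega_t$, and the norm of its moment map is
$$
\rho_t=\sqrt{|p|^2+t^2}.
$$
Where $\rho_t>0$, its Hamiltonian flow $R_t^s$ is rotation about the axis given by the moment map, and so has period $2\pi$. For $t=0$ this is the unit speed geodesic flow.

Let $\kappa=\pm1$. For large $c$ there is a smooth function $G$ on $[0,3]$ with the following properties: $G(r)=c+2\pi\kappa r$ on $[0,1]$; $G$ is constant near $r=2$; $G$ is positive on $[0,3)$, with $G(3)=0$ and $G'(3)<0$; and $G-rG'>0$ everywhere. Let
$$
X_t=\bigl\{(z,w)\in T^\ast S^2\times\C\colon \rho_t(z)\le 3,\ \pi|w|^2\le G(\rho_t(z))\bigr\},
$$
with the sum of $\omega_t$ and the area form of $\C$. For $t\ne0$ this is a compact symplectic manifold with smooth boundary and $c_1=0$.

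Where $w\neq0$ we use the coordinates $z$ and $\theta=\arg(w)/2\pi\in\R/\Z$ on $\pa X_t$. In these coordinates the symplectic form restricts to $\omega_t+d(G(\rho_t)\,d\theta)$. On $\{0<\rho_t<1\}$ the diffeomorphism
$$
\Psi_t(z,\theta)=\bigl(R_t^{-2\pi\kappa\theta}(z),\theta\bigr)
$$
pulls this form back to $\omega_t$. Define
$$
Y_t=\bigl(\{\rho_t<1\}\times\R/\Z\bigr)\cup_{\Psi_t}\bigl(\pa X_t\cap\{\rho_t>\tfrac12\}\bigr).
$$
Let $\Omega_t$ be the $2$-form on $Y_t$ which is $\omega_t$ on the first piece and the restriction of the symplectic form on the second. The closed manifolds $Y_t$ and the forms $\Omega_t$ depend smoothly on $t$, {\em also at $t=0$}. For $t\ne0$ the map $\Psi_t$ is defined on the whole first piece, and it identifies $(Y_t,\Omega_t)$ with $\pa X_t$.

For $t=0$ we have $\Psi_0^\ast(\lambda+G\,d\theta)=\lambda+c\,d\theta$. Hence $\Omega_0=d\alpha$, where $\alpha$ equals $\lambda+c\,d\theta$ on the first piece and is the restriction of the standard Liouville form of $T^\ast S^2\times\C$ on the second. Since $G-rG'>0$, this is a contact form, and it is positive for the boundary orientation.

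The form $\alpha$ is supported by the open book with binding $\{w=0\}$ and pages $\{\theta=\mathrm{const}\}$. On $\{|p|\le 2\}$ the return map of its Reeb flow is the geodesic flow for time $-G'(|p|)$. This time goes from $-2\pi\kappa$ near the zero section to $0$ at $|p|=2$. The two values of $\kappa$ thus give the monodromies $\tau^2$ and $\tau^{-2}$. We choose the latter.

Trivialize the family $Y_t$ near $t=0$. Then $\Omega_t\to d\alpha$ as $t\to0$. Since
$$
\Omega_t+s\,d\alpha=(1+s)\Bigl(d\alpha+\frac{\Omega_t-d\alpha}{1+s}\Bigr),
$$
it follows that $X_t$ is a weak filling of $(Y_0,\ker\alpha)$ for small $t\ne0$.
\end{proof}

\subsection{Raising the dimension}\label{s:raise}
For a contact form $\alpha$ on $Y$, let $Y\times D(R)$ denote the product of $Y$ with the open disk of radius $R$ in $\C$. It carries the contact form $\alpha+\lambda_\st$, where $\lambda_\st=\frac12r^2\,d\vartheta$ in polar coordinates. The next lemma combines constructions from \cite{Pr}, \cite{MNW}, and \cite{Gi}. We include a proof.

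\begin{lma}\label{l:large}
Let $(X,\omega)$ be a weak filling of $(Y^{2n+1},\ker\alpha)$ and let $R>0$. There is a closed aspherical surface $\Sigma$, and a contact structure on $Y\times\Sigma$, which contains a copy of $Y\times D(R)$ and is weakly filled by $X\times\Sigma$.
\end{lma}

\begin{proof}
By Bourgeois's theorem \cite{B} there is a contact form on $Y\times T^2$ of the form
$$
\beta=\alpha_0+\phi_1\,dx+\phi_2\,dy,
$$
where $\ker\alpha_0=\ker\alpha$ and $\phi_1,\phi_2$ are functions on $Y$. The submanifold $Y\times\{0\}$ is contact. It has a neighborhood contactomorphic to $Y\times D(\delta)$, for some $\delta>0$, which induces the product framing.

Let $\pi\colon\Sigma\to T^2$ be a $k$-fold cyclic cover, totally branched over $0$ and one other point. With the contact form $\pi^\ast\beta$, the preimage of $Y\times(D(\delta)-\{0\})$ is contactomorphic to $Y\times(D(\sqrt k\,\delta)-\{0\})$. For large $k$ it contains $Y\times D$, where $D$ is a disk of radius $R$ at positive distance from $0$. Translation of the disk changes $\lambda_\st$ by an exact form, which can be absorbed by the Reeb flow of $\alpha$. Thus $Y\times D$ is contactomorphic to $Y\times D(R)$.

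Let $A=\pi^\ast(\phi_1\,dx+\phi_2\,dy)$. Let $\eta$ be a $1$-form on $\Sigma$ which equals $\lambda_\st$ near the two branch points, and whose support is so small that $\eta$ vanishes on $Y\times D$. For $b>0$ and $0<\epsilon\le1$ put
$$
\beta_\epsilon=\alpha_0+\epsilon A+b\epsilon^2\eta.
$$
Then $\epsilon^{-2}\beta_\epsilon\wedge(d\beta_\epsilon)^{n+1}$ equals
$$
\pi^\ast\bigl(\beta\wedge(d\beta)^{n+1}\bigr)
+b(n+1)\bigl(\alpha_0\wedge d\eta+\epsilon\,\eta\wedge dA\bigr)\wedge(d\alpha_0)^n.
$$
The first term is non-negative, and it is positive away from the branch locus. The second is positive on a neighborhood of the branch locus which is independent of $b$ and $\epsilon$. So for small $b$, all the forms $\beta_\epsilon$ are contact. By Gray stability they define isotopic contact structures, and the one with $\epsilon=1$ contains $Y\times D$.

Finally, let $\omega_\Sigma$ be an area form on $\Sigma$, and consider
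$$
\beta_\epsilon\wedge(\omega+\omega_\Sigma+s\,d\beta_\epsilon)^{n+1}
$$
as a polynomial in $s$. The coefficient of $s^{n+1}$ is positive. As $\epsilon\to0$, the remaining coefficients converge to those of $(n+1)\,\alpha_0\wedge(\omega+s\,d\alpha_0)^n\wedge\omega_\Sigma$. For $s\ge0$ this form is at least $(1+s)^n$ times a fixed volume form. Hence the whole polynomial is positive for all $s\ge0$ when $\epsilon$ is small.
\end{proof}

\begin{lma}\label{l:handle}
Let $(Z,\lambda)$ be a compact Weinstein cobordism from $Y$ to $Y'$ with a single handle, of index $k$. Equip $Y$ and $Y'$ with the restrictions of $\lambda$. If a contact manifold contains $Y\times D(R)$ as an open subset, then one can attach a handle of index $k$ to it so that the result contains $Y'\times D(R)$.
\end{lma}

\begin{proof}
The Liouville field of $(Z\times\C,\lambda+\lambda_\st)$ has a single zero, of index $k$. Its stable disk is the core of the handle of $Z$, times $\{0\}$. Inside $Z\times\C$, take the union of a thin collar of $Y\times D(R)$ and a thin Weinstein handle along this disk. Let $U$ be the upper boundary of this union. Then $U$ is an open subset of the manifold obtained by surgery along the boundary of the stable disk.

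The backward Liouville flow shrinks the $\C$-coordinate. A backward flow line from $Y'\times D(R)$ therefore either reaches $Y\times D(R)$ or converges to the zero. In both cases it crosses $U$ exactly once. Following the flow lines gives a contact embedding of $Y'\times D(R)$ into $U$.
\end{proof}

\section{Proofs}\label{S:proofs}

\begin{proof}[Proof of Theorem \ref{t:main1}]
Let $\Lambda$ be a Legendrian representative of $K$ with $\tb=-5$, and hence with $\rot=0$. Let $U$ be the Legendrian unknot with $\tb=-1$. Then $\Lambda$ and $S^2U$ have the same $\tb$ and $\rot$, and they are smoothly concordant by (K1). By Theorem \ref{t:DR}, for every large $a$ there is a Lagrangian concordance from $S^a\Lambda$ to $S^{a+2}U$.

Construct $M$ with $P=a+2$, and let $L$ be a ruling fiber on $\pa V_-$. Lemma \ref{l:cob} and \eqref{e:shift} give
$$
Y(\Lambda,S^aL)=Y(S^a\Lambda,L)\prec Y(S^{a+2}U,L)=Y(U,S^PL).
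$$
The manifold on the right contains $E(S^PL)$, which is overtwisted by Lemma \ref{l:loose}. The knot $S^aL$ has $\tw=-(2P-3)$ and $\rot=0$. So it is admissible, and the pair $(\Lambda,S^aL)$ is balanced. By Lemma \ref{l:tight}, $Y=Y(\Lambda,S^aL)$ is tight.

Every overtwisted closed connected contact $3$-manifold admits a Weinstein cobordism to every closed connected contact $3$-manifold \cite{EH2}. Joining cobordisms, we get $Y\prec Y'$ for all $Y'$.

Finally, the Seifert longitude of $K$ is glued to the curve of knot slope $-2P-2$ on the boundary of the torus knot exterior. Hence $H_1(Y)$ is cyclic of order $|\pm PQ-2P-2|$. This tends to infinity with $a$, so we obtain infinitely many diffeomorphism types.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:main2}]
We show by induction on $n\ge 2$ that there is a closed connected contact $(2n+1)$-manifold $Y$ with the following two properties. It has a weak filling on which $c_1$ vanishes on $\pi_2$, and attaching one handle of index $3$ to it gives an overtwisted manifold $Y'$. As explained at the beginning of Section \ref{S:weak}, the first property implies that $Y$ is tight.

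For $n=2$ let $Y=\OB(T^\ast S^2,\tau^{-2})$, with the filling of Lemma \ref{l:five}. Legendrian surgery along the zero section of a page multiplies the monodromy by $\tau$, see \cite{vK}. It therefore gives $\OB(T^\ast S^2,\tau^{-1})$. This is a negative stabilization of the standard sphere, and it is overtwisted by \cite{CMP}.

Suppose that $Y$, its filling $X$, and $Y'$ have been constructed in dimension $2n+1$. Since $Y'$ is overtwisted, so is $Y'\times D(R)$ for sufficiently large $R$, again by \cite{CMP}. Apply Lemma \ref{l:large} with this $R$. The resulting contact manifold $Y\times\Sigma$ is weakly filled by $X\times\Sigma$, and $c_1$ vanishes on $\pi_2(X\times\Sigma)=\pi_2(X)$. By Lemma \ref{l:handle}, attaching one handle of index $3$ gives a manifold which contains $Y'\times D(R)$ and hence is overtwisted.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c:main}]
For each $n\ge1$, Theorem \ref{t:main1} or Theorem \ref{t:main2} gives $Y^-\prec Y^+$ with $Y^-$ tight and $Y^+$ overtwisted. The property holds for $Y^+$, and hence for $Y^-$.
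\end{proof}

\appendix
\section{Convex surfaces}\label{A:A}
We collect here the results on convex surfaces used in Sections \ref{S:knots} and \ref{S:glue}. They are due to Giroux \cite{G1,G2} and Honda \cite{H1}, except where other references are given. See also \cite{EH1}.

Slopes are regarded as the vertices of the Farey tessellation, on a circle oriented by increasing slope. The symbol $[s,s']$ denotes the positive arc from $s$ to $s'$, which may pass through $\infty$. A convex torus is {\em simple} if it has two dividing curves.

A {\em layer} is a contact $T^2\times[0,1]$ with convex boundary. Slopes turn in the positive direction towards the {\em positive side} of a torus. For the neighborhood of a knot, this is the outside. Tori in a layer or in a solid torus are understood to be parallel to the boundary. A layer with boundary slopes $s_0,s_1$ is {\em minimally twisting} if all its convex tori have slopes in $[s_0,s_1]$. It is {\em non-rotative} if in addition $s_0=s_1$. A {\em basic slice} is a tight minimally twisting layer with simple boundary components whose slopes are Farey neighbors.

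\begin{itemize}
\item[(A1)] A surface can be made convex by a small perturbation which fixes given disjoint Legendrian curves of non-positive twisting, in its interior or its boundary. The twisting of such a curve is then $-\frac12$ times its number of intersections with the dividing set.

Let $A$ be a convex annulus in a tight manifold, with Legendrian boundary components $L$ and $L'$ oriented in parallel. A boundary-parallel dividing arc gives a bypass, and there is such an arc along $L$ if $\tw(L)<\tw(L')$. If $\tw(L')<0$ and all arcs from $L'$ end on $L$, then $L$ is an iterated stabilization of $L'$. The number $|\rot(L)-\rot(L')|$ equals $|\chi(A_+)-\chi(A_-)|$. In particular, it is at most the number of dividing arcs with both ends on the same boundary component.

\item[(A2)] Attach a bypass to the positive side of a convex torus of slope $s$, along a ruling curve of slope $r\ne s$. If the torus is not simple, the slope is unchanged and two dividing curves disappear. If it is simple, then so is the new torus, and the new slope is the Farey neighbor of $s$ in $(s,r]$ which is closest to $r$. For the negative side one uses $[r,s)$.

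\item[(A3)] In a tight layer with boundary slopes $s_0\ne s_1$, every slope in $[s_0,s_1]$ is the slope of a simple torus. This torus can be chosen to cut off a minimally twisting layer on the side of $s_0$. In a tight layer which is not minimally twisting, all slopes occur. In a tight solid torus all layers are minimally twisting, and the slopes of convex tori are exactly those between the meridian, excluded, and the boundary slope, included. Each of them is realized by a simple torus.

\item[(A4)] There are two basic slices with given slopes, distinguished by a sign. Let $v_0,v_1$ be primitive vectors with these slopes, such that $v_1$ is reached from $v_0$ by a positive rotation through less than $\pi$. Then the relative Euler classes of the two slices are dual to $\pm(v_1-v_0)$. When a basic slice is subdivided into basic slices, all of them have its sign.

Tight minimally twisting layers with simple boundary and distinct boundary slopes correspond to assignments of signs to the edges of the shortest positive Farey path between these slopes, up to permuting the signs within continued fraction blocks. Tight solid tori with simple boundary are classified in the same way, using the shortest path between the meridian and the boundary slope. Here the edge at the meridian carries no sign.

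\item[(A5)] A tight solid torus with simple boundary whose slope is a Farey neighbor of the meridian is unique. It is called {\em standard}. It is a standard neighborhood of a Legendrian knot $C$, and the Legendrian divides on its boundary are Legendrian isotopic to $C$. The two basic slices with slopes $\tw(C)-1$ and $\tw(C)$ are the closures of $N(C)-N(S_\pm C)$.

\item[(A6)] A tight non-rotative layer with one simple boundary component embeds in an invariant neighborhood of that component. It is itself invariant if both components are simple.

Let $T$ be a convex boundary torus of a tight manifold, and let $W_1,W_2$ be non-rotative collars of $T$ whose other boundary components are simple. Fill these simple components by standard solid tori with the same meridian. Then the two resulting solid tori are contactomorphic relative to $T$. This is Honda's theorem that non-rotative outer layers are disk-equivalent \cite{H2}.

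\item[(A7)] (Isotopy discretization, \cite{Co,H3}.) Two smoothly isotopic convex tori are connected by a finite sequence of convex tori in which consecutive members are disjoint and parallel. If the two tori contain a Legendrian curve $C$ and are isotopic relative to $C$, then there is such a sequence of tori containing $C$, in which each member is parallel to the preceding one and lies in one of its closed sides.
\end{itemize}

\end{document}
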